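\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\let\eps\varepsilon
\def\reals{{\mathbb R}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\X{\mathcal X}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Comparing Lines in $\reals^3$ by Depth in Almost Linear Time,\\ with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chazelle, Edelsbrunner, Guibas, Sharir, and Stolfi (1996) showed how to decide in $O(n^{4/3+\eps})$ time whether each of $n$ red lines in $\reals^3$ passes above each of $n$ blue lines. This is the \emph{line towering problem}. Chan and Zheng (2022) improved the bound to $O(n^{4/3})$, and it has remained open whether the exponent $4/3$ can be lowered.

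We solve the problem deterministically in $O(n^{1+\eps})$ time, for any $\eps>0$. Within the same bound we find, for every red line, the first blue line that it meets when dropped from above. The proof partitions the points at which pairs of lines are vertically visible, following an idea of Aronov, Ezra, and Zahl.

As an application, given $n$ lines in general position in $3$-space, we compute a depth order or exhibit a depth cycle in $O(n^{1+\eps})$ time. The best exponent known for this problem had been $4/3$ since 1992.
\end{abstract}

\section{Introduction}

\paragraph*{The Towering Problem.}
Consider two non-vertical lines in $\reals^3$ whose $xy$-projections cross at a single point. We say that one passes \emph{below} the other if it is strictly lower over that point. In their study of lines in space, Chazelle, Edelsbrunner, Guibas, Sharir, and Stolfi~\cite{CEGSS} showed that all red--blue pairs can be compared at once in $O(n^{4/3+\eps})$ time. The best bound known to us is due to Chan and Zheng:

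\begin{theorem}[Line Towering \cite{CZ}]
Given $n$ red and $n$ blue lines in $\reals^3$, one can decide in $O(n^{4/3})$ time whether some red line passes below some blue line.
\end{theorem}

The exponent $4/3$ comes from Pl\"ucker coordinates, which turn the question into one about points and halfspaces in $\reals^5$. That more general question appears to need $n^{4/3}$ time. Erickson~\cite{Er96} proved such a lower bound for a class of partitioning algorithms. Moreover, $n$ points and $n$ halfspaces in $\reals^5$ can have $\Theta(n^{4/3})$ containments without forming a $K_{2,2}$; see Chan and Har-Peled~\cite{CH}. Erickson's survey~\cite{Er95} of problems believed to have complexity about $n^{4/3}$ includes problems on lines in space. To our knowledge, however, no reduction from Hopcroft's point--line incidence problem to towering has been found, and neither has a faster algorithm.

\paragraph*{Model of Computation.}
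We work on a real RAM and use only arithmetic operations and comparisons. All algorithms are deterministic, and nothing is assumed about the size or spread of the coordinates. Constants of proportionality may depend on $\eps$.

\paragraph*{Our Result.}
We show that the correct exponent for towering is $1$. The \emph{gap} $g(\rho,\beta)$ of two lines with crossing projections is the height of $\rho$ minus the height of $\beta$ over the crossing point. If $\rho$ is translated down from $z=+\infty$, it meets the line of smallest gap first.

\begin{theorem}\label{thm:drop}
Let $R$ and $B$ be sets of non-vertical lines in $\reals^3$, with $n$ lines in total. For any $\eps>0$, one can find in $O(n^{1+\eps})$ total time, for every $\rho\in R$, a line $\beta\in B$ minimizing $g(\rho,\beta)$ among those whose projections cross that of $\rho$. In particular, the towering problem can be solved in $O(n^{1+\eps})$ time.
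\end{theorem}

Call a pair $(\rho,\beta)$, with $\rho$ red and $\beta$ blue, a \emph{conflict} if $\rho$ passes below $\beta$. The algorithm is a recursion based on the following decomposition.

\begin{theorem}[Informal Version]\label{thm:informal}
Suppose that there are few conflicts among a constant number of suitably chosen representatives of $R$ and $B$. Then one can find in $O(n)$ time a constant number of pairs $(R_i,B_i)$, with $R_i\subseteq R$ and $B_i\subseteq B$, such that every conflict lies in some $R_i\times B_i$ and $\sum_i(|R_i|+|B_i|)^{1+\eps}\le\frac12n^{1+\eps}$.
\end{theorem}

The exact statement is Theorem~\ref{thm:decomp}. The first step of its proof uses an idea that Aronov, Ezra, and Zahl~\cite{AEZ} devised for constructing space decompositions for curves. They partition the multiset of \emph{points of vertical visibility} of pairs of curves, instead of the curves themselves, and repeat on the points not yet accounted for. In the cells that remain few projections cross, and planar random sampling finishes the job.

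We likewise partition the visibility points of potential conflicts. In our first step, partitioning these points either produces a cheap subproblem, or isolates a family of red lines whose projections do not cross and which all twist in the same direction. In the second step, planar random sampling shows that such a family also yields a cheap subproblem. We then repeat on the conflicts that are left. Parallel slabs, in the projection plane and in a dual plane, take the place of the partitioning polynomial of~\cite{AEZ}.

Several other ingredients are borrowed. Lemma~\ref{lem:basic}(c) is a form of semi-algebraic regularity~\cite{FPS,TY}. The choice of a scale in Lemma~\ref{lem:strata} is in the spirit of density-increment arguments for ordered graphs~\cite{MT}. The sampling bound is of Clarkson--Shor type~\cite{CS}, and the final iteration is the greedy covering algorithm~\cite{Lo}.

\paragraph*{An application: Detecting depth cycles for lines in $\reals^3$.}
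Write $\ell\prec\ell'$ if $\ell$ passes below $\ell'$. This relation may contain cycles. If it does not, a linear extension of it is called a \emph{depth order}. The papers~\cite{AEZ,AS} ask how to remove the cycles by cutting the lines. We ask how quickly one can tell whether there is a cycle at all. Chazelle et al.~\cite{CEGPSSS} gave a randomized $O(n^{4/3+\eps})$-time algorithm for lines, and de Berg, Overmars, and Schwarzkopf~\cite{BOS} obtained the same bound for segments.

\begin{theorem}\label{thm:sort}
Given $n$ pairwise disjoint non-vertical lines in $\reals^3$, no two with parallel projections, one can compute in $O(n^{1+\eps})$ time either their depth order or three lines that form a cycle.
\end{theorem}

Section~\ref{sec:app} proves this theorem. It also gives an output-sensitive algorithm for reporting conflicts, an almost linear Zarankiewicz-type bound, and a test of whether a map between planar point sets is non-expansive.

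\section{A Decomposition for Red and Blue Lines in $3$-Space}

This section proves Theorems~\ref{thm:informal} and~\ref{thm:drop}. Fix a rational $0<\eps\le1/2$.

\paragraph{Coordinates and predicates.}
We identify $(a,b,c,d)\in\reals^4$ with the line $\ell=\{(t,at+b,ct+d):t\in\reals\}$. After a rotation about the $z$-axis, every input line has this form. We call $a$ the \emph{slope} of $\ell$, and write $\bar\ell$ for its projection $y=ax+b$. Lines of equal slope are never in conflict. No general position is assumed in this section.

A predicate on at most six lines is \emph{simple} if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$ in their coordinates. Every predicate used below comes from a fixed finite list of first-order formulas by assigning values to real parameters, such as the corners of a box or the entries of a change of coordinates. By quantifier elimination~\cite{BPR}, all of them are simple for a suitable absolute constant $D$, which we now fix.

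We need the following theorem. A hyperplane \emph{crosses} a set if it meets the set without containing it.

\begin{theorem}[Matou\v sek \cite{Ma}]\label{thm:mat}
Let $P$ be a set of $n$ points in $\reals^N$, with $N$ fixed, and let $2\le s<n$. Then $P$ can be partitioned into classes of size between $s$ and $2s$, each enclosed in a relatively open simplex, so that every hyperplane crosses $O((n/s)^{1-1/N})$ of the simplices. If $n/s=O(1)$, the partition can be computed in $O(n)$ time.
\end{theorem}

Let $\psi\colon\reals^4\to\reals^N$ list the non-constant monomials of degree at most $D$. Given a set $L$ of more than $T$ lines, apply Theorem~\ref{thm:mat} to $\psi(L)$ with $s=\lceil|L|/T\rceil$. We get at most $T$ classes, each of at most $4|L|/T$ lines. Intersect each simplex with a large open cube, to obtain a bounded relatively open polytope $\Delta$ with $O(1)$ vertices. The set of lines $\psi^{-1}(\Delta)$ is the \emph{cell} of the class. Cells are indexed by their classes and may overlap. Choose one member of each class as its \emph{representative}. We call this structure a \emph{$T$-partition} of $L$.

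\begin{definition}
A pair of $T$-partitions of $R$ and $B$ is \emph{sparse} if at most $T^{2-\eps}$ red--blue pairs of representatives are conflicts. Its \emph{graph} joins a red cell $X$ to a blue cell $Y$ if $X\times Y$ contains a conflict, not necessarily between input lines. For each edge $e$ we fix one such conflict $(\rho_e,\beta_e)$, the \emph{witness} of $e$.
\end{definition}

Different edges at the same cell may have different witness lines. Most of our work goes into the next lemma.

\begin{lemma}\label{lem:main}
There is $\kappa=\kappa(\eps)>0$ such that the following holds for all sufficiently large $T$. For every sparse pair of $T$-partitions and every probability measure $\mu$ on the edges of its graph, there are sets $\A$ of red cells and $\B$ of blue cells with
\[
\mu(\A\times\B)^{1-\eps}>T^\kappa\cdot\frac{|\A|+|\B|}{T}.
\]
\end{lemma}

Put $K=T^\kappa$, and assume for a contradiction that
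\begin{equation}\label{eq:spread}
\mu(\A\times\B)^{1-\eps}\le K(|\A|+|\B|)/T\qquad\text{for all }\A,\B.
\end{equation}

We use the following terms, in which all implied constants depend only on $\eps$, and not on $\kappa$. A quantity is \emph{moderate} if it is at most $K^{O(1)}$, \emph{substantial} if it is at least $K^{-O(1)}$, and \emph{negligible} if it is at most $K^{O(1)}T^{-\Omega(1)}$. The proof has a bounded number of steps. We choose $\kappa$ at the end, so small that for large $T$ each negligible quantity is smaller than any substantial quantity with which it is compared. An event holds \emph{almost always} if it fails with negligible probability.

The mass $\mu(V)$ of a cell $V$ is the mass of its incident edges. This defines a probability measure on the cells of each color. A random cell or edge is \emph{diffuse} if its law is at most a moderate multiple of $\mu$.

\begin{lemma}\label{lem:basic}
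\begin{enumerate}[(a)]
\item Every set $\A$ of cells of one color has $\mu(\A)\le8K^2(|\A|/T)^\eps$.
\item Suppose a set $E$ of edges is partitioned into classes of mass at most $\theta$, and every cell is incident to at most $h$ classes. Then $\mu(E)\le2hK\theta^\eps$.
\item If $V_1,\dots,V_m$ are independent diffuse cells, $m\le6$, then any fixed simple predicate is almost always constant on $V_1\times\dots\times V_m$.
\item Independent diffuse red and blue cells are almost always non-adjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Split the cells of the other color into at most $2T/|\A|$ groups of size at most $|\A|$. By~\eqref{eq:spread}, each group contributes at most $(2K|\A|/T)^{1/(1-\eps)}\le4K^2(|\A|/T)^{1+\eps}$.

(b) By~\eqref{eq:spread}, a class incident to $u$ cells has mass at most $\theta^\eps Ku/T$. The numbers $u$ sum to at most $2hT$.

(c) Each polynomial of the predicate has the form $F(\psi(\ell_1),\dots,\psi(\ell_m))$, where $F$ is affine in each argument separately. Let $\Delta_i$ be the polytope of $V_i$, and let $W_i$ consist of its vertices and one fixed point $w_i\in\Delta_i$. Fix $i$ and condition on the other cells. Substituting points of $W_j$ for all $j\ne i$ gives $O(1)$ affine functions of the $i$th argument. By Theorem~\ref{thm:mat} and (a), almost always each of them has constant sign on $\Delta_i$.

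Suppose this holds for every $i$. We show by induction on $m$ that $F$ has constant sign on $\prod\Delta_i$. By the inductive hypothesis, the signs of $F(\cdot,u_2,\dots,u_m)$ at the vertices of $\Delta_1$ do not depend on the points $u_j\in\Delta_j$. The signs of an affine function at the vertices determine whether it has constant sign on $\Delta_1$, and which sign that is. The sign is constant when $u_j=w_j$ for all $j$, so the claim follows.

(d) At most $T^{1-\eps/2}$ red representatives conflict with more than $T^{1-\eps/2}$ blue ones. By (a), the representatives of the two cells are almost always not in conflict. Now apply (c) to the conflict predicate.
\end{proof}

\subsection{The First Step: Partitioning the Points of Vertical Visibility}\label{sec:first}

Besides $\bar\ell$, we associate with $\ell=(a,b,c,d)$ its \emph{dual projection} $\ell^\circ$, the line $y=ax+c$. To an edge $e$ we attach two points,
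\[
p(e)=(x(e),y(e))=\bar\rho_e\cap\bar\beta_e,\qquad
p^\circ(e)=(x^\circ(e),y^\circ(e))=\rho_e^\circ\cap\beta_e^\circ .
\]
We call $x,y,x^\circ,y^\circ$ the four \emph{coordinates} of $e$. The witness lines are vertically visible over $p(e)$. To interpret $p^\circ(e)$, note that the non-vertical planes containing $\rho=(a,b,c,d)$ are the graphs of the functions
\[
\Pi_{\rho,s}(x,y)=cx+d-s(y-ax-b),\qquad s\in\reals.
\]
Put $\Pi_e=\Pi_{\rho_e,x^\circ(e)}$. Its gradient is $(y^\circ(e),-x^\circ(e))$. Its graph contains $\rho_e$ and is parallel to $\beta_e$, so all of $\beta_e$ lies strictly above it.

Two edges are \emph{compatible} if the red cell of each is non-adjacent to the blue cell of the other. Independent diffuse edges are almost always compatible. If $e,e'$ are compatible and the projections below cross, then
\begin{equation}\label{eq:pair}
(\Pi_{e'}-\Pi_e)(\bar\rho_{e'}\cap\bar\beta_e)>0>(\Pi_{e'}-\Pi_e)(\bar\rho_e\cap\bar\beta_{e'}).
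\end{equation}
Indeed, over the first point $\rho_{e'}$ is at least as high as $\beta_e$, which is above $\Pi_e$. The second inequality is symmetric.

\begin{lemma}\label{lem:normal}
There are a set $E_0$ of edges of substantial mass and a linear change of the coordinates $x,y$ with the following properties. In the cells incident to $E_0$, all red lines have slopes in $[1/3,3]$ and all blue lines have slopes in $[-3,-1/3]$. Each of the four coordinates takes any given value on a subset of $E_0$ of negligible mass.
\end{lemma}

\begin{proof}
Let $\theta$ be a substantial number. Sort the slopes of all representatives and mark every $\lceil\theta T\rceil$th one. This splits $\reals$ into $O(1/\theta)$ \emph{pieces}, namely the marked values and open intervals. Each open piece contains the slopes of at most $\theta T$ representatives. Discard the edges at cells whose slopes do not all lie in one piece. Their mass is negligible by Lemma~\ref{lem:basic}(c). Then shrink each piece to the convex hull of the witness slopes in it.

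Call two originally open pieces \emph{close} if they are equal, or if their distance is less than the length of each. A piece is close to at most one piece of equal or greater length on either side, so there are $O(1/\theta)$ close pairs. By~\eqref{eq:spread}, each such pair carries edges of mass $O(K^2\theta^{1+\eps})$. Choose $\theta$ so that these masses sum to at most $1/2$. No edge has both slopes at the same marked value. Hence a substantial set $E_0$ of edges has its red and blue witness slopes in two intervals of lengths $l,l'$ at a positive distance $\delta\ge\min(l,l')$. By enlarging degenerate intervals slightly, we may assume $l,l'>0$.

Linear changes of coordinates act on slopes by arbitrary M\"obius maps. These preserve the cross-ratio $ll'/(\delta(\delta+l+l'))$, which here is at most $1$. So the two intervals can be sent to $[1/\tau,\tau]$ and $[-\tau,-1/\tau]$, where $(\tau-1/\tau)^2/4\le1$ and thus $\tau<3$. Perturb the linear map so that distinct points $p(e)$ differ in both coordinates, and likewise for $p^\circ(e)$. By Lemma~\ref{lem:basic}(c), after we discard a negligible part of $E_0$ the slope bounds hold throughout the incident cells.

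By~\eqref{eq:pair}, compatible edges of $E_0$ have $p(e)\ne p(e')$ and $p^\circ(e)\ne p^\circ(e')$. So if a coordinate is constant on a subset of $E_0$ of mass $m$, then $m^2$ is negligible, and so is $m$.
\end{proof}

We use the new coordinates from now on. For each coordinate and each substantial $\theta$, we can partition $E_0$ into $O(1/\theta)$ \emph{slabs} of mass at most $\theta$, whose values in that coordinate span pairwise disjoint closed intervals. We use the same name for a slab and its interval.

Given a moderate number of axis-parallel boxes, call a cell \emph{regular} if for each box $Q$ the predicates ``$\bar\ell$ meets $Q$'' and ``$\ell^\circ$ meets $Q$'' are constant on the cell. Irregular cells have negligible total mass. If an edge at a regular cell has $p(e)\in Q$, then the projection of \emph{every} line in that cell meets $Q$. The same holds for $p^\circ(e)$ and dual projections. The relevant boxes will be clear from the context.

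\begin{definition}
A \emph{$k$-fan} consists of a set $\X$ of red cells of substantial total mass, each of positive mass, and sets $E_1,\dots,E_k\subseteq E_0$ of edges with red ends in $\X$, such that $\mu(E_j(X))/\mu(X)$ is substantial for all $X\in\X$ and all $j$. Here $E_j(X)$ is the set of edges of $E_j$ at $X$. The fan is \emph{separated} in a coordinate if the values of that coordinate on $E_1,\dots,E_k$ span pairwise disjoint intervals. A \emph{subfan} is a fan obtained by dropping indices and shrinking the sets.
\end{definition}

The sizes $k$ will depend only on $\eps$. Random choices from a set of cells or edges are made in proportion to $\mu$. If $X\in\X$ is diffuse and $e$ is drawn from $E_j(X)$, then $e$ and its blue end are diffuse.

Suppose a fan is separated in $x$ and $y$. Let $Q_j$ be the bounding box of $p(E_j)$, with the indices ordered from left to right. Any line $\rho$ of a regular cell of $\X$ has a projection of positive slope that meets all the boxes. Hence $Q_{j+1}$ lies strictly northeast of $Q_j$. For $e\in E_j$, the line $\bar\beta_e$ has negative slope and meets $Q_j$, so it passes strictly above the earlier boxes and strictly below the later ones. For $1<j<k$ we conclude that
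\begin{equation}\label{eq:between}
\bar\rho\cap\bar\beta_e\ \text{ lies on $\bar\rho$ between a point of $Q_{j-1}$ and a point of $Q_{j+1}$.}
\end{equation}

\begin{lemma}\label{lem:dich}
For every $h^2$-fan there is a substantial number $\gamma$ with the following property. For every partition of $E_0$ into a moderate number of classes, there is an $h$-subfan in which either
\begin{enumerate}[(i)]
\item the sets $E_j$ are contained in $h$ distinct classes, one each, or
\item the edges at each red cell all lie in one class, which may depend on the cell, and $\mu(E_j)\ge\gamma$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let there be $M$ classes, and fix $X\in\X$. Join an index $j$ to each class that holds at least a $1/(2M)$ fraction of the mass of $E_j(X)$. These classes together hold at least half of that mass. Take a maximal matching between indices and classes. If it has at least $h$ edges, say that $X$ has type (i), and record $h$ of them.

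Otherwise more than $h(h-1)$ indices are unmatched, and they are joined only to the at most $h-1$ matched classes. So one class holds at least a $1/(2h)$ fraction of $E_j(X)$ for $h$ different indices $j$. Say that $X$ has type (ii), and record these indices but not the class.

Keep the type of larger mass, and within it the record of largest mass. Restrict each remaining $E_j(X)$ to its chosen class. For type (i) the loss is a moderate factor. For type (ii) it depends only on $h$.
\end{proof}

\begin{lemma}\label{lem:fan}
For every constant $k\ge11$ there is, possibly after exchanging the colors, a $k$-fan separated in all four coordinates.
\end{lemma}

\begin{proof}
\emph{Separation in $x$.} Put $h=k^{16}$. Partition $E_0$ into $M$ slabs in $x$ of mass at most $\theta$, where $2hK\theta^\eps\le\mu(E_0)/4$. A slab is \emph{present} at a cell $V$ if its edges at $V$ have mass at least $\mu(V)\mu(E_0)/(4M)$. The edges whose slab is absent at one of their ends have mass at most $\mu(E_0)/2$. Among the others, those with fewer than $h$ present slabs at both ends have mass at most $\mu(E_0)/4$, by Lemma~\ref{lem:basic}(b). So in one of the colors, the cells with at least $h$ present slabs have mass at least $\mu(E_0)/8$.

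We may assume that this color is red, since exchanging the colors and applying $(x,y,z)\mapsto(x,-y,-z)$ preserves our setting. Choosing the most popular $h$-tuple of present slabs gives a $k^{16}$-fan separated in $x$.

\smallskip
\emph{From one coordinate of a plane to the other.} We claim that for $h\ge11$, an $h^2$-fan separated in $x$ has an $h$-subfan also separated in $y$. Apply Lemma~\ref{lem:dich} to slabs in $y$ of mass at most $\theta$, where $4K\theta^\eps<\gamma/2$. We must exclude case (ii).

Let $I_1<\dots<I_h$ be the $x$-intervals of the subfan, and let $\delta$ be the distance from $I_1$ to $I_h$. Some intermediate $I_j$ has length at most $\delta/9$. Remove from $E_j$ the edges at irregular cells. By Lemma~\ref{lem:basic}(b), some remaining cell has edges of $E_j$ in three slabs $S_1<S_2<S_3$, and in case (ii) this cell is blue. The projection of any of its lines meets both $I_j\times S_1$ and $I_j\times S_3$. Hence $|S_2|<3|I_j|\le\delta/3$.

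The red end of the middle edge has all its fan edges in $S_2$. The projection of any of its lines therefore meets $I_1\times S_2$ and $I_h\times S_2$, which gives $|S_2|\ge\delta/3$. This is a contradiction. The same proof applies with $x$ and $y$ exchanged, and in the dual plane.

\smallskip
\emph{From the projection plane to the dual plane.} We claim that for $h\ge2$, an $h^4$-fan separated in $x$ and $y$ has an $h$-subfan separated in $x^\circ$ or in $y^\circ$. Take slabs in $x^\circ$ (columns) and in $y^\circ$ (rows), of mass at most $\theta$ with $2K\theta^\eps<\gamma/4$. Apply Lemma~\ref{lem:dich} to the $M$ boxes of this grid. In case (i) we get $h^2$ distinct boxes. They occupy at least $h$ rows or at least $h$ columns, and the claim follows.

In case (ii), remove from $E_1$ the edges at irregular cells, and then the edges in boxes where the remaining mass is less than $\gamma/(4M)$. Mass at least $\gamma/2$ survives. Suppose that at every blue cell the surviving edges lie in a single row or in a single column. One of these two alternatives accounts for mass at least $\gamma/4$. Since every red cell uses only one box, this contradicts Lemma~\ref{lem:basic}(b), applied to the rows or to the columns.

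So some blue cell has surviving edges in two boxes that share neither a row nor a column. A line of negative slope meets both, so one of them, $P'$, is strictly northwest of the other, $P$. Each of the two is used by a substantial set of regular red cells. Draw $X$ and $X'$ independently from the sets for $P$ and $P'$, and draw $e\in E_1(X)$ and $e'\in E_4(X')$. Some outcome is compatible.

For that outcome, $p^\circ(e')$ is northwest of $p^\circ(e)$, so both partial derivatives of $\Pi_{e'}-\Pi_e$ are positive. As in~\eqref{eq:between}, the point $\bar\rho_{e'}\cap\bar\beta_e$ is southwest of a point of $Q_2$, and $\bar\rho_e\cap\bar\beta_{e'}$ is northeast of a point of $Q_3$. Thus $\Pi_{e'}-\Pi_e$ is larger at the second point, contrary to~\eqref{eq:pair}.

\smallskip
Apply the first claim, then the second, and then the first again in the dual plane. The size of the fan goes from $k^{16}$ to $k^8$, $k^2$, and $k$.
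\end{proof}

Fix such a $k$-fan, where the constant $k=k(\eps)$ will be chosen in Section~\ref{sec:second}. Let $I_1<\dots<I_k$ be its $x$-intervals and $I_j^\circ$ its $x^\circ$-intervals. By starting with a $k^2$-fan and passing to a monotone subsequence, we may assume that $I^\circ_1,\dots,I^\circ_k$ is increasing or decreasing. We call this the \emph{direction} of the fan. We also remove the irregular cells from $\X$. Put
\[
\hat I_j=\conv(I_{j-1}\cup I_{j+1}),\qquad J=\conv(I_4\cup I_{k-3}).
\]

For red lines $\rho=(a,b,c,d)$ and $\rho'=(a',b',c',d')$, put
\[
\eta_{\rho\rho'}(t)=(a'-a)t+b'-b,\qquad \zeta_{\rho\rho'}(t)=(c'-c)t+d'-d,\qquad m_{\rho\rho'}=-\zeta_{\rho\rho'}/\eta_{\rho\rho'}.
\]
The point of $\rho'$ with abscissa $t$ lies at height
\[
H_{\rho\rho'}(t,s)=\zeta_{\rho\rho'}(t)+s\,\eta_{\rho\rho'}(t)
\]
above the plane $\Pi_{\rho,s}$. So $s=m_{\rho\rho'}(t)$ describes the plane through $\rho$ and that point.

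\begin{lemma}\label{lem:twist}
Let $X,X'\in\X$ be independent and diffuse. Almost always, the following hold for all $\rho\in X$ and $\rho'\in X'$. The projections $\bar\rho,\bar\rho'$ do not meet over $J$, and their order there does not depend on the choice of $\rho,\rho'$. The function $m_{\rho\rho'}$ is strictly monotone on $J$, in the direction of the fan.
\end{lemma}

\begin{proof}
Let $j\in\{2,5,k-1\}$ and draw $e\in E_j(X)$. Almost always its blue end is non-adjacent to $X'$. Then every $\rho'\in X'$ is at least as high as $\beta_e$ where their projections cross, and so is above $\Pi_e$ there. By~\eqref{eq:between}, $H_{\rho_e\rho'}$ is positive somewhere in the rectangle $\hat I_j\times I_j^\circ$. This is a simple predicate, so almost always it holds for all of $X\times X'$. We can exchange $X$ and $X'$, and $H_{\rho'\rho}=-H_{\rho\rho'}$. Thus for all $\rho,\rho'$, the function $H=H_{\rho\rho'}$ takes both signs in each of the three rectangles. It therefore has three zeros $(t_i,s_i)$, with $t_1<t_2<t_3$ and $J\subset[t_1,t_3]$, and with the $s_i$ strictly monotone in the direction of the fan.

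Suppose $\eta$ and $\zeta$ were linearly dependent. Then the non-zero polynomial $H$ would factor, and its zeros would lie on one horizontal and one vertical line. This is impossible. So the zero set of $H$ is the graph of the non-constant M\"obius function $m$. Such a function is monotone in the same direction on both sides of its pole, if it has one, and two arguments on opposite sides have their values in the reverse order. Two of the $t_i$ are on the same side, so $m$ has the direction of the fan. Hence no two are on opposite sides, and $\eta$ has no zero in $J$. The sign of $\eta$ on $J$ is almost always constant on $X\times X'$, by Lemma~\ref{lem:basic}(c).
\end{proof}

\subsection{The Second Step: Sampling in the Plane}\label{sec:second}

Let $S=\{5,8,11,\dots\}\cap[5,k-4]$. The intervals $\hat I_j$, $j\in S$, are pairwise disjoint. Order the cells of $\X$ by the $y$-coordinates of their representatives at a fixed abscissa in $J$, breaking ties arbitrarily.

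We first find blue cells that have neighbors in several consecutive parts of this order. It is essential that the constant $C$ below does not depend on $k$.

\begin{lemma}\label{lem:strata}
There is a constant $C=C(\eps)$, independent of $k$, for which one can find substantial subsets $\X_{-2}<\X_{-1}<\X_0<\X_1<\X_2$ of $\X$, a set $S'\subseteq S$ with $|S'|\ge|S|/C$, and probability distributions $\xi_j$ on blue cells for $j\in S'$, such that
\[
\xi_j(Y)\le C\,\pi_{i,j}(Y)\qquad\text{for all }i,\ j\in S',\ Y.
\]
Here $\pi_{i,j}$ is the law of an edge obtained by drawing $X\in\X_i$ and then $e\in E_j(X)$, and $\pi_{i,j}(Y)$ is the probability that its blue end is $Y$.
\end{lemma}

\begin{proof}
Logarithms and entropies are in base $2$. Let $q=2^{\lceil24/\eps\rceil}$, and let $M=q^m$ be a moderate power of $q$. Single cells have negligible mass, so we can split $\X$ into $M$ consecutive groups, each holding between $1/(2M)$ and $2/M$ of its mass. Draw $X\in\X$ and an independent uniform $j\in S$, and then $e\in E_j(X)$. Let $W$ be the group of $X$, and let $Z=(j,Y)$, where $Y$ is the blue end of $e$.

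Suppose that $\mathrm H(W\mid Z)\le\frac\eps4\log M$. By Markov's inequality, with probability at least $1/2$ the outcome satisfies $\Pr[W\mid Z]\ge M^{-\eps/2}$. The edges of these outcomes have mass at least a substantial number $\gamma$ that does not depend on $M$. Classify them by $W$. A red cell meets one class, and a blue cell meets at most $kM^{\eps/2}$. Lemma~\ref{lem:basic}(b) gives $\gamma\le4kKM^{-\eps/2}$. We choose $M$ so that this is false. Thus $\mathrm H(W\mid Z)>\frac\eps4\log M$.

Write $W$ with $m$ digits in base $q$. By the chain rule there is a prefix such that, conditioned on it, the next digit $w$ has $\mathrm H(w\mid Z)\ge\frac\eps4\log q$. We condition on this prefix from now on. Call a value $z$ \emph{rich} if at least five digits have probability at least $q^{-2}$ given $Z=z$. For any other value, $\mathrm H(w\mid Z=z)\le\log5+(\log q)/q\le3$. So $Z$ is rich with probability at least $\eps/8$. Hence the same five digits serve for a set of rich values of probability at least $\eps/(8q^5)$. Let $\xi$ be the law of $Z$ conditioned on that set, and let $\X_{-2},\dots,\X_2$ be the sets of cells given by the prefix followed by these digits.

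Given $X\in\X_i$, the index $j$ is still uniform. With $C_0=8q^7/\eps$ we therefore have $\xi(j,Y)\le C_0\pi_{i,j}(Y)/|S|$, and in particular $\xi(j)\le C_0/|S|$. Let $S'=\{j:\xi(j)\ge1/(2|S|)\}$. This set has $\xi$-probability at least $1/2$, so $|S'|\ge|S|/(2C_0)$. Take $\xi_j=\xi(\cdot\mid j)$ and $C=2C_0$.
\end{proof}

Let $\nu_i$ be $\mu$ conditioned on $\X_i$. By Lemma~\ref{lem:twist} and averaging, some cell of $\X_0$ has a representative whose projection $o$ has the following property. Apart from cells of negligible mass, all lines in the cells of $\X_1\cup\X_2$ project strictly above $o$ over $J$, and all lines in the cells of $\X_{-1}\cup\X_{-2}$ project strictly below $o$ over $J$. We fix this line $o$.

\paragraph{Regions defined by three red lines.}
Let $\Omega$ be the set of lines of negative slope in the $xy$-plane that pass strictly above $Q_4$ and strictly below $Q_{k-3}$. Such a line crosses the projection of every line in a cell of $\X$ over $J$. Describe $\lambda\in\Omega$ by its slope $w$ and by the abscissa $v$ of $\lambda\cap o$. Let $\Omega_j$ be the part of $\Omega$ with $v\in\hat I_j$. By~\eqref{eq:between}, $\bar\beta_e\in\Omega_j$ for all $j\in S$ and $e\in E_j$.

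Let $\sigma\in\{-1,1\}$, and let $\rho_1,\rho_2,\rho_3$ be lines in cells of $\X_{2\sigma},\X_\sigma,\X_{-\sigma}$, respectively. The triple is \emph{orderly, of sign $\sigma$}, if $\bar\rho_1,\bar\rho_2,o,\bar\rho_3$ are disjoint over $J$ and appear in this order, from the top if $\sigma=1$ and from the bottom if $\sigma=-1$, and if $m_{\rho_1\rho_2}$ and $m_{\rho_1\rho_3}$ are strictly monotone on $J$ in the direction of the fan. For three independent diffuse cells in these sets, almost always all triples of their lines are orderly.

Over any $\lambda\in\Omega$, an orderly triple has three points in a vertical plane, with the point of $\rho_2$ in the middle. Define
\[
U(\rho_1,\rho_2,\rho_3)=\{\lambda\in\Omega:\text{the middle point is strictly above the chord joining the other two}\}.
\]
The height of a line $\beta$ is an affine function along $\bar\beta$. So if $\bar\beta\in\Omega$ and $g_i=g(\rho_i,\beta)$, then
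\begin{align}
g_1<g_2\text{ and }g_3\le g_2&\quad\Longrightarrow\quad\bar\beta\in U(\rho_1,\rho_2,\rho_3),\label{eq:in}\\
g_2\le g_1\text{ and }g_2\le g_3&\quad\Longrightarrow\quad\bar\beta\notin U(\rho_1,\rho_2,\rho_3).\label{eq:out}
\end{align}
Write $U\succ_jU'$ if $U\setminus U'$ meets $\Omega_j$. Two regions \emph{cross at $j$} if both $U\succ_jU'$ and $U'\succ_jU$.

\begin{lemma}\label{lem:cross}
The regions of two orderly triples of the same sign cross at no more than $c_0$ indices $j\in S$, where $c_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $t_i\in J$ be the abscissa of $\lambda\cap\bar\rho_i$. The chord lies in the plane $\Pi_{\rho_1,s}$ with $s=m_{\rho_1\rho_3}(t_3)$. Hence $\lambda\in U(\rho_1,\rho_2,\rho_3)$ if and only if
\[
\eta_{\rho_1\rho_2}(t_2)\,\bigl(m_{\rho_1\rho_3}(t_3)-m_{\rho_1\rho_2}(t_2)\bigr)>0.
\]
The first factor has sign $-\sigma$. Now fix $v$. We have $t_i=v+h_i/(w-a_i)$, where $a_i>0$ is the slope of $\rho_i$ and $h_i$ is the offset of $\bar\rho_i$ above $o$ at abscissa $v$. The offsets $h_2$ and $h_3$ have signs $\sigma$ and $-\sigma$. So as $w$ increases, $t_2$ and $t_3$ move monotonically in opposite directions. The second factor is therefore monotone in $w$, in a direction that depends only on $\sigma$ and the direction of the fan.

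It follows that for two regions $U,U'$ of the same sign, the fibers $U_v$ and $U'_v$ are nested for every $v$. The sets $V=\{v:U_v\not\subseteq U'_v\}$ and $V'=\{v:U'_v\not\subseteq U_v\}$ are thus disjoint. They are semi-algebraic of absolutely bounded complexity. If the regions cross at $j$, then $\hat I_j$ meets both sets, and so contains a boundary point of $V$. The intervals $\hat I_j$ are disjoint, so this happens for boundedly many $j$.
\end{proof}

\paragraph{The random experiment.}
Let $r$ be a constant to be fixed shortly. When a cell appears as an argument of $U$ or $g$, it stands for its representative.

For each sign $\sigma$, draw $r$ independent \emph{sample pairs} $(F^\sigma_s,G^\sigma_s)$, $1\le s\le r$, from $\nu_{2\sigma}\times\nu_{-\sigma}$. A cell $X\in\X_\sigma$ \emph{covers} a blue cell $Y$ if the projection of the representative of $Y$ lies in $U(F^\sigma_s,X,G^\sigma_s)$ for some $s$.

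Independently of the sample pairs, draw $j$ uniformly from $S'$. Given $j$, draw five independent \emph{stars}, numbered $u=1,\dots,5$. Star $u$ consists of a blue cell $Y^u$ drawn from $\xi_j$ and, for $i\in\{\pm1,\pm2\}$, an edge $e_i^u$ drawn from $\pi_{i,j}$ conditioned on having blue end $Y^u$. Let $X_i^u$ be the red end of this edge. By Lemma~\ref{lem:strata}, given $j$, the cell $Y^u$ is diffuse and the law of $X^u_i$ is at most $C\nu_i$. The law of $j$ is at most $C$ times the uniform law on $S$.

Given $j$, any tuple of cells that takes at most one member from each star, together with any sample cells, is independent. Below we apply Lemma~\ref{lem:basic}(c),(d) and orderliness only to such tuples. We assume their conclusions throughout, which excludes an event of negligible probability.

\begin{claim}\label{clm:A}
For distinct stars $u,u',u''$, the probability that neither $X^{u'}_{-1}$ nor $X^{u''}_1$ covers $Y^u$ is at most $2C^4\bigl(1/r+c_0r^2/|S|\bigr)$, up to a negligible term.
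\end{claim}

\begin{proof}
Write $X_{-1}=X_{-1}^{u'}$ and $X_1=X_1^{u''}$. There is a sign $\sigma$ such that $g(X_\sigma,\beta)\ge g(X_{-\sigma},\beta)\ge0$ for all $\beta\in Y^u$. Let $(\rho,\beta)$ be the witness of $e^u_{2\sigma}$. Since $g(\rho,\beta)<0$, implication~\eqref{eq:in} gives $\bar\beta\in U(\rho,X_\sigma,X_{-\sigma})$.

If $X_\sigma$ does not cover $Y^u$, then $\bar\beta\notin U(F_s^\sigma,X_\sigma,G_s^\sigma)$ for all $s$, since membership is constant on $Y^u$. As $\bar\beta\in\Omega_j$, we get $U(\rho,X_\sigma,X_{-\sigma})\succ_jU(F_s^\sigma,X_\sigma,G_s^\sigma)$. This is a simple predicate on lines from five independent cells, so we may replace $\rho$ by the representative of its cell:
\begin{equation}\label{eq:top}
U(X^u_{2\sigma},X_\sigma,X_{-\sigma})\succ_jU(F_s^\sigma,X_\sigma,G_s^\sigma)\qquad\text{for }s=1,\dots,r.
\end{equation}

We bound the probability of~\eqref{eq:top} for each fixed $\sigma$. At the cost of a factor $C^4$, we may take $j$ uniform in $S$ and the three cells on the left independent of $j$ and of each other, with laws $\nu_{2\sigma},\nu_\sigma,\nu_{-\sigma}$. Then the $r+1$ regions in~\eqref{eq:top} are exchangeable and independent of $j$. By Lemma~\ref{lem:cross}, some two of them cross at $j$ with probability at most $c_0r^2/|S|$. If no two cross, at most one of them is $\succ_j$ all the others. By symmetry, it is the first with probability at most $1/(r+1)$.
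\end{proof}

\begin{claim}\label{clm:B}
For distinct stars $u,u'$ and a sign $\sigma$, the probability that both $X_\sigma^{u'}$ covers $Y^u$ and $X_\sigma^u$ covers $Y^{u'}$ is at most $C^3c_0r^2/|S|$, up to a negligible term.
\end{claim}

\begin{proof}
Let $(\rho,\beta)$ and $(\rho',\beta')$ be the witnesses of $e^u_\sigma$ and $e^{u'}_\sigma$. If both coverings occur, then by Lemma~\ref{lem:basic}(c) there are $s,s'$ with
\[
\bar\beta'\in U:=U(F^\sigma_s,\rho,G^\sigma_s),\qquad\bar\beta\in U':=U(F^\sigma_{s'},\rho',G^\sigma_{s'}).
\]
The line $\beta$ conflicts with $\rho$ and with no line of a sample cell. So $\bar\beta\notin U$, by~\eqref{eq:out}. Likewise $\bar\beta'\notin U'$. Thus $U$ and $U'$ cross at $j$. This remains true when $\rho,\rho'$ are replaced by the representatives of their cells. At the cost of a factor $C^3$, we may take $j$ uniform in $S$ and independent of these two cells. Now apply Lemma~\ref{lem:cross} to each of the $r^2$ pairs $s,s'$.
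\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Choose $r$ large in terms of $C$, and then $k$ large in terms of $C$ and $r$, so that the bounds in the two claims, summed over all choices of stars and signs, total less than $1/2$. This is possible because $C$ does not depend on $k$. Then choose $\kappa$ small and $T$ large. There is an outcome in which none of the events in the two claims occurs.

Let $N_\sigma(u)$ be the set of $u'\ne u$ such that $X^{u'}_\sigma$ does not cover $Y^u$. Since the event of Claim~\ref{clm:B} does not occur, any two stars satisfy $u'\in N_\sigma(u)$ or $u\in N_\sigma(u')$. So at most one star has $N_{-1}(u)=\emptyset$. At most three stars have $|N_1(u)|\le1$, because four stars form six pairs. Hence one of the five stars has $u'\in N_{-1}(u)$ and $u''\in N_1(u)$ with $u'\ne u''$. This is the event of Claim~\ref{clm:A}, a contradiction. Thus~\eqref{eq:spread} is false.
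\end{proof}

\paragraph{Iterating on the remaining edges.}
We can now state the decomposition precisely.

\begin{theorem}[Theorem~\ref{thm:informal} restated]\label{thm:decomp}
Let $0<\eps\le1/2$ be rational, and let $T$ be a constant that is sufficiently large in terms of $\eps$. Given a sparse pair of $T$-partitions of $R$ and $B$, with $|R|+|B|=n$, one can compute in $O(n)$ time at most $T^2$ pairs $(R_i,B_i)$, with $R_i\subseteq R$ and $B_i\subseteq B$, such that every conflict in $R\times B$ lies in some $R_i\times B_i$ and
\[
\sum_i(|R_i|+|B_i|)^{1+2\eps}\le\tfrac12\,n^{1+2\eps}.
\]
\end{theorem}

\begin{proof}
While some edges of the graph are uncovered, apply Lemma~\ref{lem:main} to the uniform measure on them, and add the resulting product $\A_i\times\B_i$ to the cover. Let $f_i$ be the fraction of the uncovered edges that it contains, and put $w_i=(|\A_i|+|\B_i|)/T$. Then $w_i<1$ and
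\[
f_i>(Kw_i)^{1/(1-\eps)}\ge Kw_i^{1+2\eps}.
\]
There are at most $T^2$ edges, so $\sum f_i\le1+\frac12+\dots+\frac1{T^2}\le1+2\ln T$. For large $T$ this gives $\sum w_i^{1+2\eps}\le(1+2\ln T)/T^\kappa\le1/32$. Let $R_i$ and $B_i$ be the unions of the classes of the cells in $\A_i$ and $\B_i$. Then $|R_i|+|B_i|\le4nw_i$, and the inequality follows.

Adjacency of two cells is a first-order statement of constant size, so the graph can be computed in $O(1)$ time. A cover by at most $T^2$ products with $\sum w_i^{1+2\eps}\le1/32$ depends only on the graph, and can be found by exhaustive search. Listing the sets takes $O(n)$ time.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
Translating a red line vertically adds a constant to all its gaps and does not change its answer. We may therefore assume that no two red lines are vertical translates of each other.

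The algorithm is recursive. If all blue lines have the same slope, discard the red lines of that slope, which have no answer. If either color has at most $T$ lines, compare all pairs in $O(n)$ time. Otherwise, compute a $T$-partition of $B$. Let $B_0$ be the set of its representatives, together with two blue lines of different slopes if such lines exist. For each $\rho\in R$, record the line of $B_0$ of smallest gap, and translate $\rho$ vertically to make that gap zero.

Next, compute a $T$-partition of the translated red lines. No two representatives conflict, so the pair of partitions is sparse. Apply Theorem~\ref{thm:decomp} and solve each instance $(R_i,B_i)$ recursively. For each red line, return the best of its recorded line and its recursive answers.

If the optimal line $\beta$ for $\rho$ is strictly better than the recorded one, then it conflicts with the translated $\rho$. The pair then occurs in some subproblem, so the algorithm is correct. The running time satisfies $F(n)\le O(n)+\sum_iF(n_i)$ with $\sum_in_i^{1+2\eps}\le\frac12n^{1+2\eps}$. By induction $F(n)=O(n^{1+2\eps})$, and we rescale $\eps$.
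\end{proof}

\section{An Application: Detecting Depth Cycles among Lines}\label{sec:app}

We first show how to verify a proposed order. Given any list $\ell_1,\dots,\ell_n$ of non-vertical lines, we look for indices $i<j$ with $\ell_j\prec\ell_i$. Color the first half blue and the second half red, apply Theorem~\ref{thm:drop}, and recurse on both halves. This finds such a pair, or shows that none exists, in $O(n^{1+\eps})$ time.

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
Every two lines are comparable, so we can run merge sort with the relation $\prec$. Even if the relation is not transitive, the output satisfies $\ell_1\prec\ell_2\prec\dots\prec\ell_n$. This is because two consecutive outputs of a merge were either compared directly or were consecutive in one of its input lists. Now verify this order. If it passes, it is the depth order. Otherwise we have $i<j$ with $\ell_j\prec\ell_i$. Take the smallest such $j$ for this $i$. Then $j\ge i+2$ and $\ell_i\prec\ell_{j-1}\prec\ell_j\prec\ell_i$.
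\end{proof}

We record three further consequences. For part (b), Pl\"ucker coordinates and the halfspace bound of~\cite{CH} give only the exponent $4/3$.

\begin{corollary}
Let $\eps>0$.
\begin{enumerate}[(a)]
\item All $m$ conflicts among $n$ red and blue lines can be reported in $O((n+m)n^\eps)$ time.
\item If the graph of conflicts among $n$ red and blue lines contains no $K_{s,s}$, for a fixed $s$, then it has $O(n^{1+\eps})$ edges.
\item Given points $p_1,\dots,p_n$ and $q_1,\dots,q_n$ in the plane, one can decide in $O(n^{1+\eps})$ time whether $\|q_i-q_j\|\le\|p_i-p_j\|$ for all $i,j$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Store the blue lines in a balanced binary tree. At each node, use Theorem~\ref{thm:drop} to find which of the arriving red lines have a conflict in its subtree, and pass those to both children. The instances on each level have total size $O(n+m)$. The logarithmic number of levels is absorbed by rescaling $\eps$.

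(b) We may assume $\eps<1/s$. By the K\H ov\'ari--S\'os--Tur\'an theorem~\cite{KST}, the representatives of any two $T$-partitions have $O(T^{2-1/s})$ conflicts, so the pair is sparse for large $T$. If one color has at most $T$ lines, there are at most $Tn$ conflicts. Theorem~\ref{thm:decomp} and induction give the bound $Tn^{1+2\eps}$.

(c) Map a pair $p=(p^1,p^2)$, $q=(q^1,q^2)$ to the line
\[
(a,b,c,d)=(p^1+q^1,\ q^2+p^2,\ q^2-p^2,\ p^1-q^1).
\]
The differences between two such pairs satisfy $\Delta a\,\Delta d-\Delta b\,\Delta c=\|\Delta p\|^2-\|\Delta q\|^2$. When $\Delta a\ne0$, the left side is $\Delta a$ times the gap of the two lines. These pairs are therefore checked by verifying the list sorted by slope. Among lines of equal slope the condition is $\Delta b\,\Delta c\le0$, which is checked by sorting.
\end{proof}

\begin{remarks}
(a) Theorem~\ref{thm:sort} concerns full lines. For segments, computing a depth order is at least as hard as Hopcroft's problem~\cite{Er95}, so an extension to segments would give an almost linear algorithm for that problem too.

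(b) The constant $T$ grows very quickly as $\eps$ decreases, and we make no claim of practicality. We do not know whether $n^\eps$ can be replaced by a polylogarithmic factor. Theorem~\ref{thm:drop} also needs all red lines in advance, and we leave open the corresponding data structure for on-line queries.
\end{remarks}

\begin{thebibliography}{99}\small
\bibitem{AEZ} B.~Aronov, E.~Ezra, and J.~Zahl. Constructive polynomial partitioning for algebraic curves in $\reals^3$ with applications. arXiv:1904.09526, 2019.
\bibitem{AS} B.~Aronov and M.~Sharir. Almost tight bounds for eliminating depth cycles in three dimensions. \emph{Discrete Comput. Geom.} 59, 2018.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
\bibitem{BOS} M.~de Berg, M.~Overmars, and O.~Schwarzkopf. Computing and verifying depth orders. \emph{SIAM J. Comput.} 23, 1994.
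\bibitem{CH} T.~M.~Chan and S.~Har-Peled. On the number of incidences when avoiding an induced biclique in geometric settings. \emph{Proc. SODA}, 2023. arXiv:2112.14829.
\bibitem{CZ} T.~M.~Chan and D.~W.~Zheng. Hopcroft's problem, log-star shaving, 2D fractional cascading, and decision trees. \emph{Proc. SODA}, 2022. arXiv:2111.03744.
\bibitem{CEGPSSS} B.~Chazelle, H.~Edelsbrunner, L.~J.~Guibas, R.~Pollack, R.~Seidel, M.~Sharir, and J.~Snoeyink. Counting and cutting cycles of lines and rods in space. \emph{Comput. Geom.} 1, 1992.
\bibitem{CEGSS} B.~Chazelle, H.~Edelsbrunner, L.~J.~Guibas, M.~Sharir, and J.~Stolfi. Lines in space: Combinatorics and algorithms. \emph{Algorithmica} 15, 1996.
\bibitem{CS} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4, 1989.
\bibitem{Er95} J.~Erickson. On the relative complexities of some geometric problems. \emph{Proc. 7th Canad. Conf. Comput. Geom.}, 1995.
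\bibitem{Er96} J.~Erickson. New lower bounds for halfspace emptiness. \emph{Proc. FOCS}, 1996.
\bibitem{FPS} J.~Fox, J.~Pach, and A.~Suk. A polynomial regularity lemma for semialgebraic hypergraphs and its applications in geometry and property testing. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{KST} T.~K\H ov\'ari, V.~T.~S\'os, and P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloq. Math.} 3, 1954.
\bibitem{Lo} L.~Lov\'asz. On the ratio of optimal integral and fractional covers. \emph{Discrete Math.} 13, 1975.
\bibitem{Ma} J.~Matou\v sek. Efficient partition trees. \emph{Discrete Comput. Geom.} 8, 1992.
\bibitem{MT} A.~Methuku and I.~Tomon. Bipartite Tur\'an problems for ordered graphs. \emph{Combinatorica} 42, 2022.
\bibitem{TY} J.~Tidor and H.-H.~H.~Yu. Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity, Tur\'an, and Zarankiewicz results. Preprint, 2024.
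\end{thebibliography}

\end{document}
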